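\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\CH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral function without the gauge transform]
{Complete asymptotics of the spectral function of almost-periodic
Schr\"odinger operators without the gauge transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
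We give a short, self-contained proof of the theorems of Parnovski and Shterenberg on the complete asymptotic expansion, on and off the diagonal, of the spectral function of $-\Delta+b$ in $\R^d$ with periodic or almost-periodic $b$. The proof uses no gauge transform, resonance zones or pseudo-differential calculus. It applies to every real trigonometric polynomial $b$ and to every off-diagonal direction, and it gives all the coefficients explicitly.
\end{abstract}

\maketitle

\section{Introduction}

Let
\[
H=-\Delta+b
\]
be a Schr\"odinger operator in $L_2(\R^d)$, $d\ge1$. Throughout, $b$ is real-valued and bounded together with all its derivatives. The \emph{spectral function} $e_\la(x,y)$ is the kernel of the projection $\one_{(-\infty,\la]}(H)$, and $N(\la;x):=e_\la(x,x)$ is the \emph{local density of states}. For almost-periodic $b$, the mean of $N(\la;x)$ in $x$ is the integrated density of states.

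Parnovski and Shterenberg \cite{PS16} proved that, as $\la\to\infty$,
\begin{equation}\label{eq:diag}
N(\la;x)\sim\sum_{j\ge0}a_j(x)\la^{d/2-j}
\end{equation}
if $b$ is periodic, or is a generic trigonometric polynomial, or is almost-periodic and satisfies the three conditions recalled in Section~\ref{sec:results}. For the same potentials they obtained the expansion
\begin{equation}\label{eq:off}
e_\la(x,y)\sim\sum_{q\ge0}\la^{\frac{d-1}4-\frac q2}
\Bigl(\acute a_q(x,y)\cos(\sqrt\la\,|x-y|)+\grave a_q(x,y)\sin(\sqrt\la\,|x-y|)\Bigr),
\end{equation}
provided that $x-y$ is orthogonal to no non-zero integer combination of the frequencies of $b$. Our purpose is to prove both results by elementary means. The genericity assumption and the restriction on the direction of $x-y$ turn out to be unnecessary.

Here is a brief account of earlier work. Complete expansions were found for compactly supported potentials in \cite{PoSh} and for periodic potentials on the line in \cite{ShSh}. The integrated density of states was treated in \cite{PS09} for $d=2$ and in \cite{PS12} for all $d$. The proof in \cite{PS16} builds on \cite{PS12}. It divides the momentum space into resonance zones, conjugates $H$ by a gauge transform to an almost block-diagonal operator, and integrates the contributions of the blocks. The expansions obtained on different energy intervals must then be matched and freed of spurious terms. The notes \cite{Ga} explain the gauge transform for periodic potentials and $d\le2$. For $d=1$, a refinement of it handles all potentials with bounded derivatives \cite{GPS}.

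The work closest to ours is that of Ivrii \cite{Iv}, who gave a shorter proof of the diagonal expansion, under the conditions of \cite{PS12} and for a much wider class of semiclassical operators than we consider. His scheme has three steps:
\begin{enumerate}
\item the momentum hardly changes during polynomially long times;
\item hence a wave leaves its starting point and does not come back in such times;
\item hence, by a Tauberian argument, the short-time propagator determines the spectral function to all orders.
\end{enumerate}
We take this scheme from \cite{Iv}. There, step (1) still requires the resonance zones and the gauge transform, and the other two steps rely on general theorems of microlocal analysis.

The main simplification here is a direct proof of step (1). A state with energy close to $\mu$ has its Fourier transform concentrated within a bounded number of frequency steps from a thin shell around the sphere $|\xi|^2=\mu$. By linear algebra, a chain of such steps cannot travel far along the shell. So if we enlarge a set of momenta by everything that can be reached from it, the set grows only slightly, and the sharp Fourier projection onto the enlarged set almost commutes with $H$ at energy $\mu$. The operator $H$ is never transformed. Since we bound only the diameter of a chain, and not the number of its points, no genericity is needed. Step (2) then follows from the continuity equation. In step (3) we use the classical heat parametrix in imaginary time, which produces the expansion in its final form.

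The ingredients have well-known predecessors. Lemma~\ref{lem:chain} is a variant of Bourgain's cluster lemma \cite{Bo} (see also \cite{BM}), and of the bounds on resonant clusters in \cite{PS12,KPS}. Lemma~\ref{lem:shell} is an estimate of Combes--Thomas type \cite{CT} in the momentum variable. The use of well-chosen sharp Fourier projections is in the spirit of \cite{Pa}. A result on momentum localisation on the torus, obtained through unitary transformations, appears in \cite{Gr}. Lemma~\ref{lem:escape} is a simple minimal velocity estimate, cf.\ \cite{HSS}. The parametrix goes back to Hadamard and to \cite{MP}, and the Tauberian argument is the usual Fourier one, cf.\ \cite{Ho}. No result of these papers is used in our proofs.

Section~\ref{sec:results} contains the hypotheses and the theorems, and Section~\ref{sec:aux} states a uniform expansion and reduces it to two lemmas. The first lemma is proved in Section~\ref{sec:smooth}. Steps (1) and (2) occupy Sections~\ref{sec:momentum} and~\ref{sec:escape}. In Section~\ref{sec:proof} we prove the second lemma and read off \eqref{eq:diag} and \eqref{eq:off}.

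\section{Notation and main results}\label{sec:results}

By a \emph{frequency set} we mean a finite set $\Theta\subset\R^d$ with $0\in\Theta=-\Theta$; the same convention is in force in \cite[\S6.1]{PS16}. We write $\Theta_k:=\Theta+\dots+\Theta$ ($k$ summands) and $\Theta_0:=\{0\}$, so that $\Theta_k$ increases with $k$. A trigonometric polynomial with frequencies in $\Theta$ is a linear combination of the functions $e^{i\lu\theta,x\ru}$, $\theta\in\Theta$.

The conditions imposed on an almost-periodic potential in \cite{PS16} are the following.

\smallskip
{\bf Condition A.} Any $d$ integer combinations of the frequencies of $b$ generate a discrete group.

\smallskip
{\bf Condition B.} For every $k\in\N$ and all large $\rho$ there are a frequency set $\Theta(k;\rho)$, made up of frequencies of $b$ of length at most $\rho^{1/k}$, and a trigonometric polynomial $p$ with frequencies in this set, such that $\|b-p\|_\infty<\rho^{-k}$.

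\smallskip
{\bf Condition C.} For all $k,\tilde k\in\N$ these sets can be chosen so that, for large $\rho$, two bounds hold. First, the non-zero vectors of $\Theta(k;\rho)_{\tilde k}$ have length at least $\rho^{-1/k}$. Second, if two subspaces are spanned by such vectors and neither contains the other, then the sine of the angle between them is at least $\rho^{-1/k}$.

\smallskip
Three classes are covered in \cite{PS16}: periodic potentials, trigonometric polynomials satisfying A, and almost-periodic potentials satisfying A, B and C. We replace them by a single hypothesis.

\begin{defn}
Let $R\ge1$. A finite set $\Theta\subset\R^d$ is \emph{$R$-regular} if $|\theta|\le R$ for all $\theta\in\Theta$, and $\dist(\theta,V)\ge R^{-1}$ whenever $V$ is the span of a (possibly empty) subset of $\Theta$ and $\theta\in\Theta\setminus V$.
\end{defn}

Clearly, a subset of an $R$-regular set is $R$-regular.

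\smallskip
{\bf Condition R.} For every $k\in\N$ and all large $R$ there are a frequency set $\Theta$ and a trigonometric polynomial $p$ with frequencies in $\Theta$ such that $\|b-p\|_\infty\le R^{-k}$ and $\Theta_k$ is $R$-regular.

\begin{lem}\label{lem:classes}
Condition {\rm R} holds if $b$ is a trigonometric polynomial, or is periodic, or satisfies Conditions {\rm B} and {\rm C}.
\end{lem}

\begin{proof}
A fixed finite set is $R$-regular for all large $R$, which settles the first case.

Let $b$ be periodic, with dual lattice $\Gamma^\dagger$. Take $\Theta=\{\theta\in\Gamma^\dagger:|\theta|\le R^{1/(2d)}\}$ and let $p$ be the corresponding partial Fourier sum. As $b$ is smooth, $\|b-p\|_\infty\le R^{-k}$ for large $R$. The vectors of $\Theta_k$ have length at most $kR^{1/(2d)}\le R$. If $\theta_1,\dots,\theta_m\in\Theta_k$ form a basis of $V$ and $\theta\in\Theta_k\setminus V$, then for large $R$
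\[
\dist(\theta,V)=\frac{|\theta_1\wedge\dots\wedge\theta_m\wedge\theta|}{|\theta_1\wedge\dots\wedge\theta_m|}
\ge\frac{c}{(kR^{1/(2d)})^m}\ge R^{-1},
\]
because the numerator is the length of a non-zero vector of the fixed lattice $\bigwedge^{m+1}\Gamma^\dagger$.

In the third case we may assume $k\ge2$. Use Conditions B and C with $\tilde k=k$ and $\rho=R^{k/2}$, and put $\Theta=\Theta(k;\rho)$. Then $\|b-p\|_\infty\le R^{-k}$, and each non-zero $\theta\in\Theta_k$ satisfies $R^{-1/2}\le|\theta|\le kR^{1/2}\le R$. If $V\ne\{0\}$ and $\theta\notin V$, then neither of $V$ and $\R\theta$ contains the other, so $\dist(\theta,V)\ge|\theta|R^{-1/2}\ge R^{-1}$.
\end{proof}

The expansions will be written in terms of the heat coefficients, defined by $u_0:=1$ and
\begin{equation}\label{eq:u}
u_\nu(x,y):=-\int_0^1s^{\nu-1}(Hu_{\nu-1})(y+s(x-y),y)\,ds,\qquad\nu\ge1,
\end{equation}
where $H$ acts in the first variable. By induction, each $u_\nu$ is bounded on $\R^d\times\R^d$ together with all its derivatives. Let $C_d$ be the volume of the unit ball in $\R^d$ divided by $(2\pi)^d$.

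\begin{thm}\label{th:diag}
Suppose that $b$ satisfies Condition {\rm R}. Then for every $L\in\N$
\[
N(\la;x)=\sum_{j=0}^La_j(x)\la^{d/2-j}+O(\la^{d/2-L-1}),\qquad
a_j(x)=C_d\,u_j(x,x)\prod_{l=0}^{j-1}\Bigl(\frac d2-l\Bigr),
\]
as $\la\to\infty$, uniformly in $x\in\R^d$.
\end{thm}

For the second theorem put $\gamma_j(a):=\frac1{8^jj!}\prod_{l=1}^j\bigl(4a^2-(2l-1)^2\bigr)$ and $r:=|x-y|$.

\begin{thm}\label{th:off}
Suppose that $b$ satisfies Condition {\rm R}. Then for every $L\in\N$
\[
e_\la(x,y)=\sum_{q=0}^{L}c_q(x,y)\la^{\frac{d-1}4-\frac q2}
\sin\Bigl(\sqrt\la\,r-\frac{\pi(d-1)}4+\frac{\pi q}2\Bigr)+O\bigl(\la^{\frac{d-1}4-\frac{L+1}2}\bigr)
\]
as $\la\to\infty$, uniformly in all $x,y$ with $r$ in a compact subset of $(0,\infty)$. Here
\[
c_q(x,y)=\frac2{(2\pi r)^{(d+1)/2}}\sum_{\nu=0}^q2^{-\nu}r^{2\nu-q}\,\gamma_{q-\nu}\Bigl(\frac d2-\nu\Bigr)u_\nu(x,y).
\]
\end{thm}

\begin{rem}
Expanding the sine gives \eqref{eq:off}. By Lemma~\ref{lem:classes}, these two theorems therefore contain both main theorems of \cite{PS16}. Formula \eqref{eq:u} gives $u_1(x,x)=-b(x)$ and $u_2(x,x)=\frac12b(x)^2-\frac16\Delta b(x)$, in agreement with the values of $a_1$ and $a_2$ listed there.
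\end{rem}

From now on we assume Condition R, put $\rho:=\sqrt\la$, and take $\rho$ large. We fix $r_0>0$ and consider only points with $|x-y|\le r_0$. Both $f\ll g$ and $f=O(g)$ mean $|f|\le Cg$. The constant may depend on $b$, $r_0$, and fixed indices and cut-off functions, but never on $\rho$, $x$, $y$, the time $t$ or the energy $\mu$. We write $O(\rho^{-\infty})$ for a quantity that is $O(\rho^{-k})$ for every $k$. Finally, $H_0:=-\Delta$, $D:=-i\nabla$, and $P_A:=\one_A(D)$ is the Fourier projection associated with a Borel set $A\subset\R^d$.

\section{A uniform expansion and auxiliary results}\label{sec:aux}

The spectral function of $H_0$ vanishes for $\mu\le0$, and for $\mu>0$ it equals
\[
e^0_\mu(x,y)=(2\pi)^{-d}\mu^{d/2}\int_{|\xi|\le1}e^{i\sqrt\mu\,\lu x-y,\xi\ru}\,d\xi .
\]
Differentiation under the integral sign gives
\begin{equation}\label{eq:free}
\partial_\mu^\nu e^0_\mu(x,y)\ll\mu^{(d-\nu)/2},\qquad\mu\ge1.
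\end{equation}
Both main theorems will be read off from one formula.

\begin{thm}\label{th:uniform}
For every $n\in\N$, uniformly in $|x-y|\le r_0$,
\[
e_\la(x,y)=\sum_{\nu=0}^{n-1}u_\nu(x,y)\,\partial_\la^\nu e^0_\la(x,y)+O(\rho^{d-n}).
\]
\end{thm}

For $s\in\Z$ let $\CH_s$ be the Sobolev space with norm $\|v\|_s:=\|(1-\Delta)^sv\|$; norms without an index refer to $L_2$. Multiplication by a function that is bounded with all its derivatives is bounded in every $\CH_s$. Hence $(H+\|b\|_\infty+1)^s$ is an isomorphism of $\CH_s$ onto $L_2$, by induction for $s\ge0$ and by duality for $s<0$. The spectral theorem now gives
\begin{equation}\label{eq:calculus}
\|f(H)\|_{\CH_s\to\CH_{s+m}}\ll\sup_\mu(1+|\mu|)^m|f(\mu)|,\qquad m=0,1,\dots,
\end{equation}
and likewise for $H_0$. In particular, $e^{-itH}$ is bounded in each $\CH_s$ uniformly in $t$. The delta-function $\de_y$ belongs to $\CH_{-d}$, and its norm does not depend on $y$. Thus, for rapidly decreasing $f$, the operator $f(H)$ has the continuous kernel $f(H)(x,y)=(f(H)\de_y,\de_x)$.

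Since $H$ is bounded below, $e_\la$ is the kernel of $\one_{[-\la,\la]}(H)$. We smooth this indicator function as follows. Fix a real even $\zeta\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $T>0$ put $\kappa_T(\mu):=\frac1{2\pi}\int\zeta(t/T)e^{-it\mu}dt=T\kappa_1(T\mu)$ and
\begin{equation}\label{eq:fT}
f_T(\mu):=(\one_{[-\la,\la]}*\kappa_T)(\mu)=\int\frac{\sin\la t}{\pi t}\,\zeta(t/T)\,e^{-it\mu}\,dt.
\end{equation}
As $\kappa_1$ is a Schwartz function with integral $1$, for every $L$ we have, uniformly in $T$,
\begin{equation}\label{eq:tail}
\one_{[-\la,\la]}(\mu)-f_T(\mu)\ll\bigl(1+T\bigl||\mu|-\la\bigr|\bigr)^{-L}.
\end{equation}
Also,
\begin{equation}\label{eq:fprime}
f_T'(\mu)=\kappa_T(\mu+\la)-\kappa_T(\mu-\la).
\end{equation}
The border between short and long times will be
\[
\tau:=\rho^{-1/2}.
\]
If $f$ is $\one_{[-\la,\la]}$, or $f_\tau$, or a derivative of $f_\tau$, then \eqref{eq:calculus}, \eqref{eq:tail} and \eqref{eq:fprime} give the crude bound
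\begin{equation}\label{eq:crude}
\|f(H)\|_{\CH_s\to\CH_{s+4d}}+\|f(H_0)\|_{\CH_s\to\CH_{s+4d}}\ll\rho^{8d}.
\end{equation}

\begin{lem}\label{lem:short}
For every $n\in\N$,
\[
f_\tau(H)(x,y)=\sum_{\nu=0}^nu_\nu(x,y)\,\partial_\la^\nu e^0_\la(x,y)+O(\rho^{4d-n/4}).
\]
\end{lem}

\begin{lem}\label{lem:long}
We have $e_\la(x,y)=f_\tau(H)(x,y)+O(\rho^{-\infty})$.
\end{lem}

Theorem~\ref{th:uniform} follows from these two lemmas: take enough terms in Lemma~\ref{lem:short} to make its remainder as small as required, and estimate the surplus terms by \eqref{eq:free}.

\section{The smoothed spectral function}\label{sec:smooth}

This section does not use Condition R. We begin with the free operator.

\begin{lem}\label{lem:free}
For every $\nu\ge0$ we have $(-1)^\nu f_\tau^{(\nu)}(H_0)(x,y)=\partial_\la^\nu e^0_\la(x,y)+O(\rho^{-\infty})$.
\end{lem}

\begin{proof}
We omit $x,y$ from the notation. Integration by parts and \eqref{eq:fprime} give
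\[
(-1)^\nu\int f_\tau^{(\nu)}(\mu)\,de^0_\mu=(-1)^\nu\int\kappa_\tau^{(\nu)}(\mu-\la)\,e^0_\mu\,d\mu+O(\rho^{-\infty}).
\]
The term with $\kappa_\tau(\mu+\la)$ is negligible because $e^0_\mu$ vanishes for $\mu<0$ and $\tau\la=\rho^{3/2}$.

Take $L>\nu+d$, and let $q$ be the Taylor polynomial of $e^0_\mu$ at $\mu=\la$ of degree $L-1$. Then
\[
e^0_\mu-q(\mu)\ll\rho^{d-L}|\mu-\la|^L\qquad\text{for all }\mu\in\R.
\]
For $|\mu-\la|\le\la/2$ this follows from \eqref{eq:free}; for other $\mu$ it holds for $e^0_\mu$ and $q(\mu)$ separately. So replacing $e^0_\mu$ by $q(\mu)$ changes the last integral by $O(\rho^{d-L}\tau^{-L})=O(\rho^{d-L/2})$. Since $\zeta=1$ near $0$, all moments of $\kappa_\tau$ of positive order vanish. Therefore $(-1)^\nu\int\kappa_\tau^{(\nu)}(\mu-\la)q(\mu)\,d\mu=q^{(\nu)}(\la)=\partial_\la^\nu e^0_\la$. As $L$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
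Fix $y$ and regard $u_\nu$ as a function of $x$. Integration by parts in \eqref{eq:u} gives the transport equation
\[
\nu u_\nu+\lu x-y,\nabla u_\nu\ru=-Hu_{\nu-1},\qquad\nu\ge1.
\]
The free propagator $K_t:=e^{-itH_0}\de_y$ satisfies $2it\nabla K_t=-(x-y)K_t$. Hence
\[
(-i\partial_t+H)\bigl((it)^\nu u_\nu K_t\bigr)=(it)^\nu(Hu_\nu)K_t-(it)^{\nu-1}(Hu_{\nu-1})K_t,
\]
where the last term is absent for $\nu=0$. Thus $U(t):=\sum_{\nu=0}^n(it)^\nu u_\nu K_t$ solves
\[
(-i\partial_t+H)U=(it)^n(Hu_n)K_t,\qquad U(0)=\de_y,
\]
and Duhamel's formula yields $\|e^{-itH}\de_y-U(t)\|_{-d}\ll|t|^{n+1}$. We multiply this difference by $\frac{\sin\la t}{\pi t}\zeta(t/\tau)$ and integrate in $t$. By \eqref{eq:fT}, the result is
\[
v:=f_\tau(H)\de_y-\sum_{\nu=0}^n(-1)^\nu u_\nu\,f_\tau^{(\nu)}(H_0)\de_y,
\]
so $\|v\|_{-d}\ll\tau^{n+1}\le\rho^{-n/2}$. On the other hand, $\|v\|_{3d}\ll\rho^{8d}$ by \eqref{eq:crude}. Consequently,
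\[
|v(x)|\ll\|v\|_d\le\|v\|_{-d}^{1/2}\|v\|_{3d}^{1/2}\ll\rho^{4d-n/4},
\]
and it remains to apply Lemma~\ref{lem:free}.
\end{proof}

\section{Resonant chains and conservation of momentum}\label{sec:momentum}

All the geometry we need is in the next lemma. Its bound depends neither on the radius of the shell nor on the number of steps.

\begin{lem}\label{lem:chain}
Let $M\ge R^2\ge1$ and $\mu\in\R$. Suppose that $\eta_0,\dots,\eta_n\in\R^d$ satisfy $\bigl||\eta_j|^2-\mu\bigr|\le M$, and that all steps $\eta_{j+1}-\eta_j$ belong to one $R$-regular set. Then
\[
|\eta_n-\eta_0|\le4M(3R^2)^d.
\]
\end{lem}

\begin{proof}
Let $V_j$ be the span of the first $j$ steps, let $\Pi_j$ be the orthogonal projection onto $V_j$, and put $q_j:=|\Pi_j\eta_0|+2M$. Since $\eta_j-\eta_0\in V_j$, we have $|\Pi_j\eta_j|^2-|\Pi_j\eta_0|^2=|\eta_j|^2-|\eta_0|^2\le2M$. Therefore
\begin{equation}\label{eq:qj}
|\Pi_j\eta_j|\le q_j\qquad\text{and}\qquad|\eta_j-\eta_0|=|\Pi_j\eta_j-\Pi_j\eta_0|\le2q_j.
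\end{equation}

Consider the step $\theta:=\eta_{j+1}-\eta_j$. If $\theta\in V_j$, then $q_{j+1}=q_j$. Otherwise $\theta=\Pi_j\theta+a\omega$, where $\omega$ is a unit vector orthogonal to $V_j$ and $a\ge R^{-1}$. From $2\lu\eta_j,\theta\ru=|\eta_{j+1}|^2-|\eta_j|^2-|\theta|^2$ we get $|\lu\eta_j,\theta\ru|\le2M\le q_j$. Hence
\[
a|\lu\eta_0,\omega\ru|=a|\lu\eta_j,\omega\ru|=|\lu\eta_j,\theta\ru-\lu\Pi_j\eta_j,\theta\ru|\le2Rq_j,
\]
and so $q_{j+1}\le q_j+|\lu\eta_0,\omega\ru|\le3R^2q_j$.

The second case raises the dimension of $V_j$, so it occurs at most $d$ times. As $q_0=2M$, we obtain $q_n\le2M(3R^2)^d$, and \eqref{eq:qj} completes the proof.
\end{proof}

Fix $k\in\N$ and put
\[
R:=\rho^{1/(8d)},\qquad M:=\rho^{1/2}.
\]
Condition R, with $8dk$ in place of $k$, provides $\Theta$ and $p$ such that
\[
\|b-p\|_\infty\le\rho^{-k}\qquad\text{and}\qquad\Theta_{4k+3}\text{ is $R$-regular}.
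\]
For $\mu\in\R$ we define
\[
E^\mu:=\one_{[\mu-1,\mu+1]}(H),\qquad
S^\mu:=\bigl\{\xi:\bigl||\xi|^2-\mu\bigr|\le M\bigr\},\qquad
X^\mu:=S^\mu+\Theta_{2k},
\]
and we drop the superscript when $\mu$ is fixed.

\begin{lem}\label{lem:shell}
Uniformly in $\mu\in\R$ we have $\|(1-P_X)E\|\ll\rho^{-k}$.
\end{lem}

\begin{proof}
Put $Q_j:=1-P_{S+\Theta_j}$. Multiplication by $p$ shifts Fourier supports by vectors of $\Theta$, so $Q_jp=Q_jpQ_{j-1}$ for $j\ge1$. Next, $Q_j$ commutes with $H_0$, and $|H_0-\mu|\ge M$ on its range. Finally, $(H-\mu)E=E(H-\mu)E$ has norm at most $1$. These three facts give
\begin{align*}
M\|Q_jE\|&\le\|Q_j(H_0-\mu)E\|\le\|Q_j(H-\mu)E\|+\|Q_jbE\|\\
&\le\|Q_jE\|+(\|b\|_\infty+1)\|Q_{j-1}E\|+\rho^{-k}.
\end{align*}
Thus $\|Q_jE\|\ll\rho^{-1/2}\|Q_{j-1}E\|+\rho^{-k}$. Apply this $2k$ times, starting from $\|Q_0E\|\le1$.
\end{proof}

\begin{lem}\label{lem:momentum}
Fix $c>0$ and $N\in\N$. Let $A\subset\{|\xi|\le4\rho\}$ and $B\subset\R^d$ be Borel sets with $\dist(A,B)\ge c\rho$. Then, uniformly in such sets and in $|t|\le\rho^N$,
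\[
\|P_Be^{-itH}P_A\|=O(\rho^{-\infty}).
\]
\end{lem}

\begin{proof}
\emph{Step 1: a set separating $A$ from $B$.} Fix $\mu$. Join $\xi$ and $\xi+\theta$ by an undirected edge whenever $\xi\in X$ and $\theta\in\Theta$. Let $\Omega$ consist of $A$ and all points connected to $A$ by a finite path. Since $\Theta$ is finite, $\Omega$ is a Borel set.

Both ends of every edge lie in $S+\Theta_{2k+1}$. So, given a path $\xi_0,\dots,\xi_n$ with $n\ge1$, we can choose $\eta_j\in S$ with $\xi_j-\eta_j\in\Theta_{2k+1}$. Then $\eta_{j+1}-\eta_j\in\Theta_{4k+3}$, and Lemma~\ref{lem:chain} gives
\[
|\xi_n-\xi_0|\le2R+4M(3R^2)^d\ll\rho^{3/4}.
\]
Hence $\Omega\cap B=\emptyset$. The projection $P:=P_\Omega$ thus satisfies $PP_A=P_A$ and $P_BP=0$.

\emph{Step 2: $P$ is almost conserved at energy $\mu$.} By construction, $\one_\Omega(\xi+\theta)=\one_\Omega(\xi)$ for $\xi\in X$ and $\theta\in\Theta$. This implies $[p,P]P_X=0$. Since $[H,P]=[b-p,P]+[p,P]$, Lemma~\ref{lem:shell} shows that $\|[H,P]E\|\ll\rho^{-k}$. Therefore
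\begin{equation}\label{eq:comm}
\bigl\|[e^{-isH},P]E\bigr\|
=\Bigl\|\int_0^se^{-i(s-\sigma)H}[H,P]E\,e^{-i\sigma H}\,d\sigma\Bigr\|\ll|s|\rho^{-k}.
\end{equation}

Fix a non-negative $h\in C_0^\infty(-1,1)$ with $\sum_{l\in\Z}h(\,\cdot-l)=1$, and put $G:=e^{-itH}h(H-\mu)$. Then $G=\int\hat h(s)e^{is\mu}e^{-i(t+s)H}ds$ with a fixed Schwartz function $\hat h$. By \eqref{eq:comm}, $\|[G,P]E\|\ll(1+|t|)\rho^{-k}$. Replacing $t$ by $-t$ and taking adjoints, we get the same bound for $E[G,P]$. Since $G=EGE$, we also have $(1-E)[G,P](1-E)=0$. Altogether,
\begin{equation}\label{eq:window}
\|P_BGP_A\|=\|P_B[G,P]P_A\|\le\|[G,P]\|\ll(1+|t|)\rho^{-k}.
\end{equation}

\emph{Step 3: summation over energies.} Let $\Lambda:=\lceil\rho^{k/2}\rceil$. The function $1-\sum_{|l|\le\Lambda}h(\sigma-l)$ lies between $0$ and $|\sigma|/\Lambda$, and $\|HP_A\|\ll\rho^2$. Summing \eqref{eq:window} over the integers $\mu\in[-\Lambda,\Lambda]$, we obtain
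\[
\|P_Be^{-itH}P_A\|\ll\Lambda(1+|t|)\rho^{-k}+\rho^2\Lambda^{-1}\ll\rho^{N+2-k/2}.
\]
The left-hand side does not depend on $k$, which is arbitrary.
\end{proof}

\section{Escape of wave packets}\label{sec:escape}

Fix a smooth function $\chi$ with values in $[0,1]$, supported in $\{1/4\le|\xi|\le4\}$ and equal to $1$ on $\{1/2\le|\xi|\le2\}$. Put $g_y:=\chi(D/\rho)\de_y$. This is $\rho^d$ times a fixed Schwartz function of $\rho(\,\cdot-y)$. So $\|g_y\|_s\ll\rho^{2s+d/2}$ for $s\ge0$, and the $L_2$-norm of $g_y$ outside the ball of radius $1/2$ about $y$ is $O(\rho^{-\infty})$. The same is true with any other function from $C_0^\infty$ in place of $\chi$.

\begin{lem}\label{lem:escape}
For every $N\in\N$ we have $(e^{-itH}g_y,g_x)=O(\rho^{-\infty})$ uniformly in $\tau\le|t|\le\rho^N$.
\end{lem}

\begin{proof}
Exchanging $x$ and $y$ if necessary, we assume $t>0$. Put $c:=1/16$. By a partition of unity, $\chi$ is a finite sum of smooth functions $\tilde\chi$, each supported in a set $\{|\xi|\le4,\ \lu\xi,\omega\ru\ge3c\}$ with some unit vector $\omega$. Take one of them and put $\psi(t):=e^{-itH}\tilde\chi(D/\rho)\de_y$. Since $g_x$ is concentrated near $x$, it is enough to show that
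\begin{equation}\label{eq:goal}
\int_{|z-y|\le r_0+1}|\psi(t,z)|^2\,dz=O(\rho^{-\infty}),\qquad\tau\le t\le\rho^N.
\end{equation}
Lemma~\ref{lem:momentum}, with $A=\rho\supp\tilde\chi$ and $B=\{\lu\xi,\omega\ru\le2c\rho\}$, gives
\begin{equation}\label{eq:forward}
\|P_B\psi(t)\|=O(\rho^{-\infty}),\qquad0\le t\le\rho^N.
\end{equation}

Choose a real Schwartz function $\varphi$ on $\R$ with $\int\varphi^2=1$ whose Fourier transform is supported in $[-c,c]$. Put
\[
\ell(t,z):=\rho\bigl(\lu z-y,\omega\ru+1-2c\rho t\bigr),\qquad
\Phi:=\varphi(\ell),\qquad W:=\int_\ell^\infty\varphi(s)^2\,ds.
\]
The quantity $I(t):=\int W|\psi|^2dz$ measures the mass left behind a plane that moves in the direction $\omega$ with speed $2c\rho$. At $t=0$ we have $W=O(\rho^{-\infty})$ for $|z-y|\le1/2$, so $I(0)=O(\rho^{-\infty})$.

The function $\psi$ is smooth in $t$ with values in every $\CH_s$, and it obeys the continuity equation $\partial_t|\psi|^2=-2\operatorname{div}\im(\bar\psi\nabla\psi)$. Moreover, $\partial_tW=2c\rho^2\Phi^2$ and $\nabla W=-\rho\Phi^2\omega$. As $\Phi$ is real, we find
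\[
I'(t)=2c\rho^2\|\Phi\psi\|^2-2\rho\int\Phi^2\im(\bar\psi\,\partial_\omega\psi)\,dz
=-2\rho\bigl((\lu D,\omega\ru-c\rho)\Phi\psi,\Phi\psi\bigr).
\]
The symbol $\lu\xi,\omega\ru-c\rho$ is non-negative outside $B':=\{\lu\xi,\omega\ru<c\rho\}$. Multiplication by $\Phi$ shifts Fourier supports by at most $c\rho$, so $P_{B'}\Phi=P_{B'}\Phi P_B$. Hence
\[
I'(t)\le2\rho\,\bigl\|(\lu D,\omega\ru-c\rho)\Phi\psi\bigr\|\,\|\Phi P_B\psi\|.
\]
By \eqref{eq:calculus}, the first norm is bounded by a fixed power of $\rho$ uniformly in $t$. The second is $O(\rho^{-\infty})$ by \eqref{eq:forward}. Since $I\ge0$, integration gives $I(t)=O(\rho^{-\infty})$ for $0\le t\le\rho^N$.

If $t\ge\tau$ and $|z-y|\le r_0+1$, then $\ell\le\rho(r_0+2-2c\rho^{1/2})$, so $W\ge1/2$ for large $\rho$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first complete the proof of Theorem~\ref{th:uniform}.

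\begin{proof}[Proof of Lemma~\ref{lem:long}]
Put $F:=\one_{[-\la,\la]}-f_\tau$. We must show that $(F(H)\de_y,\de_x)=O(\rho^{-\infty})$.

\emph{Step 1: the Tauberian argument.} We claim that
\begin{equation}\label{eq:taub}
(F(H)g_y,g_x)=O(\rho^{-\infty}).
\end{equation}
By polarisation it suffices to estimate $(F(H)g,g)=\int F\,dm$, where $g=g_y+i^lg_x$, $l=0,1,2,3$, and $m$ is the (positive) spectral measure of $g$. Its Fourier transform $\hat m(t)=(e^{-itH}g,g)$ is $O(\rho^d)$ for all $t$. Fix $N$ and put $T:=\rho^N$. By Lemma~\ref{lem:escape}, $\hat m(t)=O(\rho^{-\infty})$ for $\tau\le|t|\le2T$. Hence, by \eqref{eq:fT},
\[
\int(f_T-f_\tau)\,dm=\int\frac{\sin\la t}{\pi t}\bigl(\zeta(t/T)-\zeta(t/\tau)\bigr)\hat m(t)\,dt=O(\rho^{-\infty}).
\]
Further, for every $a\in\R$, Fej\'er's formula gives
\begin{align*}
m\bigl([a,a+T^{-1}]\bigr)&\le2\int\Bigl(\frac{\sin(T(\mu-a)/2)}{T(\mu-a)/2}\Bigr)^2dm(\mu)\\
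&=\frac2T\int_{-T}^T\Bigl(1-\frac{|t|}T\Bigr)e^{ita}\hat m(t)\,dt\ll\frac{\rho^d}T.
\end{align*}
We cut $\R$ into intervals of length $T^{-1}$ and use \eqref{eq:tail} with $L=2$. This gives $\int(\one_{[-\la,\la]}-f_T)\,dm\ll\rho^{d-N}$. As $N$ is arbitrary, \eqref{eq:taub} follows.

\emph{Step 2: removal of the cut-off.} Write $\chi$ for the operator $\chi(D/\rho)$, and put
\[
Y:=F(H)-\chi F(H)\chi=(1-\chi)F(H)+\chi\bigl((1-\chi)F(H)\bigr)^*.
\]
In view of \eqref{eq:taub}, it remains to show that $(Y\de_y,\de_x)=O(\rho^{-\infty})$.

By \eqref{eq:tail}, $F=O(\rho^{-\infty})$ on the part of the spectrum of $H$ outside $[\la/2,2\la]$. For $\mu\in[\la/2,2\la]$ the set $X^\mu$ lies in $\{\rho/2\le|\xi|\le2\rho\}$, so $\|(1-\chi)E^\mu\|\ll\rho^{-k}$ for every $k$ by Lemma~\ref{lem:shell}. Covering $[\la/2,2\la]$ by $O(\rho^2)$ intervals $[\mu-1,\mu+1]$, we conclude that $\|(1-\chi)F(H)\|$, and hence $\|Y\|$, is $O(\rho^{-\infty})$. Interpolation between Sobolev spaces and \eqref{eq:crude} now give
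\[
(Y\de_y,\de_x)\ll\|Y\|_{\CH_{-d}\to\CH_d}\le\|Y\|^{1/2}\,\|Y\|_{\CH_{-2d}\to\CH_{2d}}^{1/2}=O(\rho^{-\infty}).\qedhere
\]
\end{proof}

\subsection{The diagonal case}
Since $e^0_\la(x,x)=C_d\la^{d/2}$, we have
\[
u_j(x,x)\,\partial_\la^je^0_\la(x,x)=a_j(x)\la^{d/2-j},
\]
and the functions $a_j$ are bounded. Theorem~\ref{th:uniform} with $n=2L+2$ therefore gives Theorem~\ref{th:diag}.\qed

\subsection{The off-diagonal case}
For $r=|x-y|>0$ we have $e^0_\la(x,y)=(2\pi)^{-d/2}(\rho/r)^{d/2}J_{d/2}(\rho r)$, where $J_a$ is the Bessel function. We use two classical facts, valid for every real $a$ \cite[\S\S3.2, 7.21]{Wa}: the identity $(s^aJ_a(s))'=s^aJ_{a-1}(s)$, and Hankel's expansion
\[
J_a(s)=\Bigl(\frac2{\pi s}\Bigr)^{1/2}\sum_{j=0}^{m-1}\frac{\gamma_j(a)}{s^j}
\cos\Bigl(s-\frac{\pi a}2-\frac\pi4+\frac{\pi j}2\Bigr)+O(s^{-m-1/2}),\qquad s\to+\infty.
\]
They give, uniformly for $r$ in a compact subset of $(0,\infty)$,
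\begin{align*}
\partial_\la^\nu e^0_\la(x,y)&=(2\pi)^{-d/2}2^{-\nu}(\rho/r)^{d/2-\nu}J_{d/2-\nu}(\rho r)\\
&\sim\frac{2^{1-\nu}}{(2\pi r)^{(d+1)/2}}\sum_{j\ge0}\gamma_j\Bigl(\frac d2-\nu\Bigr)r^{\nu-j}\rho^{\frac{d-1}2-\nu-j}
\sin\Bigl(\rho r-\frac{\pi(d-1)}4+\frac{\pi(\nu+j)}2\Bigr).
\end{align*}
Insert this into Theorem~\ref{th:uniform} with $n=d+L+1$ and collect the terms with $\nu+j=q$. The result is Theorem~\ref{th:off}.\qed

\end{document}
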